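\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rem}{Remark}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title[Homogeneous wild spheres]{Homogeneous wild spheres of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An ambient counterpart of the Bing-Borsuk conjecture asks whether a homogeneously embedded sphere of codimension one must be locally flat. We show that for every $n\geq 5$ there is an $(n-1)$-sphere in $\mathbb S^n$ which is not locally flat at any point, although each of its homeomorphisms extends to a homeomorphism of $\mathbb S^n$. More generally, any non-empty compact set $K\subset\mathbb S^{n-1}$ without isolated points is the wild set of an embedding for which all homeomorphisms preserving $K$ extend. This yields strongly homogeneous wild $k$-spheres in $\mathbb S^n$ for all $1\leq k\leq n-1$.
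\end{abstract}
\maketitle

\section{Introduction}

The Bing-Borsuk conjecture \cite{bb} proposes that homogeneity rules out singularities. The same question arises for embeddings. A closed set $\Sigma\subset\mathbb S^n$ is {\em homogeneously embedded} if the homeomorphisms of the pair $(\mathbb S^n,\Sigma)$ act transitively on $\Sigma$. It is {\em strongly homogeneously embedded} if, moreover, every homeomorphism of $\Sigma$ extends to a homeomorphism of $\mathbb S^n$. An old problem of taming theory asks whether a homogeneously embedded, or at least a strongly homogeneously embedded, $(n-1)$-sphere in $\mathbb S^n$ is locally flat (for background see \cite{bc}, \cite{d1} and \cite{dv}). We answer both forms of this problem negatively for all $n\geq 5$, see Theorem 1.1 below. Our method does not decide the cases $n=3,4$.

Wild homogeneous sets are known in higher codimension. Bothe \cite{bo} and Shilepsky \cite{sh} found homogeneously embedded wild simple closed curves in $\mathbb S^3$. The closest result to ours is due to Daverman \cite{d2}, who constructed strongly homogeneously embedded wild Cantor sets in $\mathbb S^n$, $n\geq 5$. By the double suspension theorem \cite{ca}, joins with homology spheres provide strongly homogeneously embedded wild $k$-spheres for $1\leq k\leq n-4$. In the opposite direction, a compactum which is homogeneous under ambient $C^1$-diffeomorphisms is a $C^1$-submanifold \cite{rss}. The Bryant-Ferry counterexamples to the Bing-Borsuk conjecture, see the survey \cite{v2}, concern the intrinsic problem only. We know of no earlier wild homogeneously embedded sphere of codimension one in any dimension.

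Throughout the paper $n\geq 5$, $m=n-2$, and $P\neq 1$ is the fundamental group of a smooth homology $m$-sphere. In particular, $P$ is not abelian. A $k$-sphere $\Sigma\subset\mathbb S^n$ is {\em locally flat at $p$} if $p$ has a neighborhood $O$ such that $(O,O\cap\Sigma)$ is homeomorphic to $(\mathbb R^n,\mathbb R^k)$.

\begin{thm}
For every $n\geq 5$ there is an $(n-1)$-sphere $\Sigma\subset\mathbb S^n$ with the following properties:
\begin{itemize}
\item[(1)] every homeomorphism of $\Sigma$ extends to a homeomorphism of $\mathbb S^n$;
\item[(2)] $\Sigma$ is not locally flat at any point;
\item[(3)] one component of $\mathbb S^n\setminus\Sigma$ has an $n$-cell as its closure, and the other one has fundamental group $P$.
\end{itemize}
\end{thm}

\begin{rem}
Any finite free product of binary icosahedral groups can serve as $P$. For $m=3$ take a connected sum of Poincar\'e spheres. For $m>3$ remove an open ball from this sum, multiply by an $(m-2)$-cell and pass to the boundary. So, by $(3)$, there are infinitely many inequivalent examples for each $n$.
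\end{rem}

Theorem 1.1 is a special case of the next result.

\begin{thm}
Let $K\subset\mathbb S^{n-1}$, $n\geq 5$, be a non-empty compact set without isolated points. Then there is an embedding $e\colon\mathbb S^{n-1}\to\mathbb S^n$, with image $\Sigma$, such that:
\begin{itemize}
\item[(1)] for a homeomorphism $h$ of $\mathbb S^{n-1}$, the map $ehe^{-1}$ extends to a homeomorphism of $\mathbb S^n$ if and only if $h(K)=K$;
\item[(2)] $\Sigma$ is locally flat at $e(p)$ if and only if $p\notin K$;
\item[(3)] one component of $\mathbb S^n\setminus\Sigma$ has an $n$-cell as its closure, and the other one, $U$, has fundamental group $P$;
\item[(4)] every neighborhood of a point of $e(K)$ contains a connected compact manifold $Y\subset U$ such that $\pi_1(Y)\cong P$ and the homomorphism $\pi_1(Y)\to\pi_1(\mathbb S^n\setminus e(K))$ is injective.
\end{itemize}
\end{thm}

\begin{cor}
If $n\geq 5$ and $1\leq k\leq n-1$, then $\mathbb S^n$ contains a strongly homogeneously embedded $k$-sphere which is nowhere locally flat.
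\end{cor}

\begin{cor}
For every $n\geq 5$ there is a compact $AR$ in $\mathbb S^n$ which is not a manifold with boundary, but whose homeomorphism group has exactly two orbits, an open $n$-manifold and an $(n-1)$-sphere.
\end{cor}

Proposition 2.1 below is an analogue of the openness principle of Valov \cite{v1}. He moved one good local configuration around a homogeneous $ANR$ by means of Effros' theorem \cite{ef}, and deduced that a cohomology membrane has no frontier away from the set on which it is spanned. By Alexander duality, cohomology does not detect the wildness of a sphere, so the analogue concerns homotopy classes of loops instead. The set of points of $\Sigma$ towards which a given loop can be pushed turns out to have no frontier in $\Sigma$ (Proposition 2.1). This proposition is not a step in the proof of Theorem 1.2. In that proof we spread one group $P$ along a surface which approaches $\Sigma$ everywhere in a locally connected way. The freedom to push a loop towards any nearby point then gives the disjoint disks property of the ambient space. The same local connectedness makes the surface unique, and uniqueness gives homogeneity.

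Two ideas are borrowed. Inserting acyclic manifolds and then recognizing a sphere by the disjoint disks property goes back to \cite{ca}, \cite{d2} and \cite{dw}. Deriving homogeneity from the uniqueness of a dense null family of modifications is the method of Jakobsche \cite{ja}.

\section{Some preliminary results}

We start with the ambient analogue of \cite[Theorem 1.2]{v1}.

\begin{pro}
Let $\Sigma\subset\mathbb S^n$ be a homogeneously embedded continuum and $\gamma$ a loop in $\mathbb S^n\setminus\Sigma$. Let $\Sigma_\gamma$ be the set of all $p\in\Sigma$ such that $\gamma$ is homotopic in $\mathbb S^n\setminus\Sigma$ to loops in arbitrarily small neighborhoods of $p$. Then $\Sigma_\gamma=\varnothing$ or $\Sigma_\gamma=\Sigma$.
\end{pro}

\begin{proof}
Clearly $\Sigma_\gamma$ is closed. The homeomorphisms of $(\mathbb S^n,\Sigma)$ form a Polish group acting transitively on $\Sigma$. If an element $g$ of this group is close to the identity, then $g\gamma$ is homotopic to $\gamma$ in $\mathbb S^n\setminus\Sigma$, so $g(\Sigma_\gamma)=\Sigma_\gamma$. By Effros' theorem, the images of a point under all such $g$ fill a neighborhood of this point in $\Sigma$. Hence, $\Sigma_\gamma$ is also open in $\Sigma$.
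\end{proof}

From now on $\mathbb S^n=\mathbb R^n\cup\{\infty\}$, $B$ is the closed unit ball of $\mathbb R^n$, $M$ is its interior and $\mathbb S^{n-1}=\partial B$. The closed unit ball of $\mathbb R^k$ is denoted by $D^k$. We fix $K\subset\mathbb S^{n-1}$ as in Theorem 1.2. General position, tubular neighborhoods and isotopy extension are used in their usual smooth forms, see \cite{hi}.

A countable family of non-empty compact subsets of $M$ is {\em $K$-null} if, for every $\varepsilon>0$, all but finitely many of its members have diameter $<\varepsilon$ and lie within $\varepsilon$ of $K$. Such a family is locally finite in $M$. If its members are disjoint, they have disjoint neighborhoods forming a $K$-null family. A $K$-null family is {\em dense} if every neighborhood of every point of $K$ contains one of its members.

A diffeomorphism of $M$ is {\em small} if it extends, by the identity on $\mathbb S^{n-1}$, to a homeomorphism of $B$. Small diffeomorphisms form a group. Diffeomorphisms which are compactly supported in disjoint open sets with $K$-null closures fit together to a small diffeomorphism. The first lemma will let us handle overlapping supports.

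\begin{lem}
A $K$-null family $\{A_j\}$ of continua can be divided into finitely many classes with the following property. For each class there are disjoint open sets, with $K$-null closures, such that every member of the class lies in one of them.
\end{lem}

\begin{proof}
Let $d(x)=1-|x|$. By local finiteness, there are numbers $2=r_0>r_1>\dots$ tending to $0$ such that every $A_j$ meeting $\{d\geq r_k\}$ lies in $\{d>r_{k+1}\}$. Say that $A_j$ has level $k$ if $r_{k+1}\leq\max d(A_j)<r_k$. Then $A_j$ lies in $L_k=\{r_{k+2}<d<r_k\}$. There are finitely many sets of level $k$, and their diameters are at most $\varepsilon_k$, where $0<\varepsilon_k\to 0$.

For $i=0,\dots,n$ consider the cubical grid with walls
$$x_l\in 2\varepsilon_k\big(i+(n+1)\mathbb Z\big),\qquad l=1,\dots,n.$$
In each of the $n$ directions, a set $A_j$ of level $k$ meets at most one wall of these $n+1$ grids. So it lies in an open cube $C_j$ of the $i$-th grid for some $i$. Classify the sets $A_j$ by $i$ and by the parity of $k$. Within one class, the open sets $L_k\cap C_j$ are equal or disjoint, and their closures form a $K$-null family.
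\end{proof}

The next lemma is a version of von Neumann's observation on sequences with the same cluster points.

\begin{lem}
Any two dense $K$-null families can be enumerated as $\{A_j\}$ and $\{A_j'\}$ so that $\{A_j\cup A_j'\}$ is $K$-null.
\end{lem}

\begin{proof}
Start with arbitrary enumerations. Every neighborhood of a point of $K$ contains infinitely many members of each family. So we can choose inductively injections $a,b\colon\mathbb N\to\mathbb N$ with $\diam(A_j\cup A'_{a(j)})\to 0$ and $\diam(A_{b(i)}\cup A'_i)\to 0$. The Schr\"oder-Bernstein construction gives a bijection consisting of pairs of the forms $(j,a(j))$ and $(b(i),i)$. This bijection is as required.
\end{proof}

By a {\em framed surface} we mean a smooth surface $F\subset M$ without boundary, closed as a subset of $M$, together with a framing $\nu_1,\dots,\nu_m$ of its normal bundle $(TM|F)/TF$. We write $F\sim F'$ if a small diffeomorphism carries $F$ with its framing to $F'$ with its framing.

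An {\em arc on $F$} is a smooth embedding $\alpha\colon[0,1]\to M$ with $\alpha^{-1}(F)=\{0,1\}$ such that $\alpha'(0)$ and $-\alpha'(1)$ represent $\nu_1$. We need the following form of isotopy extension.

\smallskip
\noindent(I) {\em A smooth deformation of $\alpha$ through arcs on $F$ is realized by an isotopy of $M$ which preserves $F$ with its framing and is supported in any given neighborhood of the track.}
\smallskip

\noindent Indeed, in tubular coordinates $F\times\mathbb R^m$ the normal part of the velocity vanishes to the second order at the ends of the arc. Hence, the velocity extends to a vector field whose normal part vanishes to the second order along $F$, and we integrate this field.

{\em Surgery} on an arc is defined by a model in $\mathbb R^n=\mathbb R\times\mathbb R^2\times\mathbb R^{m-1}$. The model arc is $[0,1]\times 0\times 0$ and the model surface is $\{0,1\}\times\mathbb R^2\times 0$. Here $\nu_1$ points into the slab between the two planes, and $\nu_2,\dots,\nu_m$ are the coordinate fields of $\mathbb R^{m-1}$. We replace two small disks about the ends of the arc by a thin smooth tube of revolution in $\mathbb R^3\times 0$. On the tube, $\nu_1$ is the outward normal and the other $\nu_i$ are still the coordinate fields.

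Let $\alpha$ be an arc on $F$. Its normal bundle has rank $m+1$, and the Stiefel manifold $SO(m+1)/SO(2)$ of $(m-1)$-frames in $\mathbb R^{m+1}$ is connected. So $\nu_2,\dots,\nu_m$ extend along $\alpha$, and there is a chart near $\alpha$ identifying $(F,\alpha)$ with the model. This Stiefel manifold is also simply connected. Hence, near $\alpha$, two such charts differ by an isotopy of charts and by a path of orthogonal transformations of the factor $\mathbb R^2$. These transformations preserve the framed tube. Thus, the result of the surgery is well defined up to a diffeomorphism supported in a small neighborhood of $\alpha$.

A {\em system on $F$} is a $K$-null family $\alpha=\{\alpha_j\}$ of disjoint arcs on $F$. Simultaneous surgery, in disjoint $K$-null neighborhoods of the arcs, gives a framed surface $F_\alpha$ which is well defined up to $\sim$. If $\alpha\cup\beta$ is a system on $F$ and the tubes are thin, then $\beta$ is a system on $F_\alpha$ and $(F_\alpha)_\beta\sim F_{\alpha\cup\beta}$. If a diffeomorphism $\varphi$ of $M$ extends to a homeomorphism of $(B,K)$, then $\varphi(F_\alpha)\sim\varphi(F)_{\varphi\alpha}$.

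\begin{lem}
Let $\alpha=\{\alpha_j\}$ and $\beta=\{\beta_j\}$ be systems on $F$. Suppose there is a $K$-null family of paths in $F$ joining $\alpha_j(i)$ to $\beta_j(i)$ for all $j$ and $i=0,1$. Then $F_\alpha\sim F_\beta$.
\end{lem}

\begin{proof}
It suffices to find a small diffeomorphism preserving the framed surface $F$ and carrying each $\alpha_j$ to $\beta_j$. Applying (I) in disjoint neighborhoods of the arcs $\beta_j$, we may assume that no $\beta_j$ meets any $\alpha_i$. Choose a $K$-null family of compact convex sets $A_j\subset M$ such that $\Int A_j$ contains $\alpha_j$, $\beta_j$ and the two corresponding paths.

Suppose some of the arcs $\alpha_i$, $i\neq j$, have already been replaced by $\beta_i$. There is a homotopy from $\alpha_j$ to $\beta_j$ in $\Int A_j$ during which the ends move along the given paths. Since $\dim F=2$, we can perturb it so that the two ends never meet each other or the ends of the other arcs. We also arrange that the moving arc always leaves $F$ in the direction $\nu_1$. The track is two-dimensional and $n\geq 5$. So, by general position, the homotopy can be made a deformation through arcs on $F$ which misses all other arcs. By (I), some diffeomorphism compactly supported in $\Int A_j$ preserves the framed surface $F$, carries $\alpha_j$ to $\beta_j$ and fixes the other arcs.

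Now divide $\{A_j\}$ into classes as in Lemma 2.2. Each of the disjoint open sets associated with the first class contains finitely many sets $A_j$, and we move the corresponding arcs of that class one after another. Together these moves form a small diffeomorphism. We repeat this for the remaining classes and compose the finitely many small diffeomorphisms obtained.
\end{proof}

Frame the sphere $\partial D^3\times 0\subset\mathbb R^3\times\mathbb R^{m-1}$ by its outward normal in $\mathbb R^3$ and the coordinate fields of $\mathbb R^{m-1}$. Its image under a smooth embedding of a neighborhood of $D^3\times 0$ into $M$ is a {\em standard sphere}, and the image of $D^3\times 0$ is {\em its ball}. A {\em family of spheres} is a union $Z$ of standard spheres whose balls are disjoint and $K$-null.

\begin{lem}
Let $Z=\bigcup S_j$ be a family of spheres whose balls miss a framed surface $F$. Let $\gamma=\{\gamma_j\}$ be a system on $F\cup Z$ such that $\gamma_j$ joins $S_j$ to $F$. Then $(F\cup Z)_\gamma\sim F$.
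\end{lem}

\begin{proof}
Let $D_j$ be the ball of $S_j$. Since $1+3<n$, by general position and (I) we may assume that the interiors of the arcs miss all balls. Then the sets $D_j\cup\gamma_j$ have disjoint $K$-null neighborhoods. Extend the chart defining $S_j$ along $\gamma_j$, as in the definition of surgery. In the resulting chart $F$ is a piece of a plane in $\mathbb R^3\times 0$, $D_j$ is a ball in $\mathbb R^3\times 0$, and $\gamma_j$ is a segment joining them. Surgery turns the plane and the sphere into a plane with a finger. The finger can be pushed back, together with the framing, by a diffeomorphism supported in the chosen neighborhood of $D_j\cup\gamma_j$. These diffeomorphisms fit together to a small one.
\end{proof}

We consider the following two conditions on a framed surface $F$:
\begin{itemize}
\item[(N1)] $F$ is connected and $\overline F\cap\mathbb S^{n-1}=K$;
\item[(N2)] every neighborhood $O$ of a point $p\in K$ contains a neighborhood $O'$ of $p$ such that any two points of $F\cap O'$ are joined by a path in $F\cap O$.
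\end{itemize}
If $F$ satisfies them, so does every $F_\alpha$, because a path can be rerouted along the boundaries of the removed disks. A {\em net} is a surface of the form $Z_\alpha$ satisfying (N1) and (N2), where $Z$ is a family of spheres and $\alpha$ is a system on $Z$. By (N1), the spheres of a net form a dense family.

\begin{lem}
Nets exist. Moreover, if $F$ satisfies {\rm(N1)} and {\rm(N2)}, then:
\begin{itemize}
\item[(a)] the points in any $K$-null family of pairs $\{y_j,y_j'\}\subset F$ can be joined by a $K$-null family of paths in $F$;
\item[(b)] if $y_j\in F$, $p_j\in K$ and $|y_j-p_j|\to 0$, then there are paths $\lambda_j$ from $y_j$ to $p_j$ with $\lambda_j([0,1))\subset F$ and $\diam\lambda_j\to 0$.
\end{itemize}
\end{lem}

\begin{proof}
For $k\geq 1$ choose a finite $2^{-k}$-dense set $K_k\subset K$. Call the points $(1-2^{-k})p$, $p\in K_k$, vertices of level $k$. Join a vertex of level $k$ by an edge to every other vertex of level $k$ or $k+1$ at distance at most $2^{3-k}$ from it. For each $p\in K$ there are vertices $v_k(p)$ of level $k$ with $|v_k(p)-p|\leq 2^{1-k}$, and consecutive ones are joined. Every vertex $(1-2^{-k})p$ belongs to such a sequence for its own $p$. Any two vertices of level $1$ are joined, so the graph is connected.

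Two vertices within $2^{-l}$ of a point $p\in K$ have levels at least $l$. Following their sequences back to level $l$, we reach two vertices within $2^{2-l}$ of $p$, which are equal or joined. The resulting edge path stays within $2^{2-l}$ of $p$. Replace the vertices by tiny standard spheres, and the edges by disjoint arcs on these spheres close to the straight segments. Surgery on these arcs gives a net.

To prove (a), note that the infimum of the diameters of paths in $F$ from $y_j$ to $y_j'$ tends to $0$. Otherwise, a subsequence of the pairs converging to a point of $K$ would contradict (N2).

As for (b), every $p\in K$ is the limit of a sequence in $F$. By (a), consecutive terms can be joined in $F$ by paths with diameters tending to $0$, and this gives a path converging to $p$. Take such a path of diameter $<1/j$ for $p_j$, and join its initial point to $y_j$ using (a).
\end{proof}

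Let $F$ be a net. Dense systems on $F$ exist, for example one short arc on each of its spheres. By Lemmas 2.3, 2.6(a) and 2.4, all dense systems $\alpha$ on $F$ give equivalent surfaces $F_\alpha$. We denote any of them by $F^+$.

\begin{pro}
$F^+\sim(F')^+$ for any two nets $F$ and $F'$.
\end{pro}

\begin{proof}
Let $F=Z_\alpha$ and $F'=Z'_{\alpha'}$. By a small diffeomorphism, shrink each ball of $Z'$ and move it off the balls of $Z$ and the arcs $\alpha$. Next, move the arcs $\alpha'$ off the same sets by general position. Both families of spheres are dense. So there is a $K$-null family $\gamma$ of arcs on $Z\cup Z'$ containing exactly one arc from each sphere of $Z'$ to $Z$. Similarly, there is a family $\gamma'$ containing exactly one arc from each sphere of $Z$ to $Z'$. We choose them so that $\alpha\cup\alpha'\cup\gamma\cup\gamma'$ is a system on $Z\cup Z'$. Let $T$ be the result of surgery on this system. With sufficiently thin tubes we have
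$$T\sim\big((F\cup Z')_\gamma\big)_{\alpha'\cup\gamma'}.$$
By Lemma 2.5, a small diffeomorphism $g$ carries $(F\cup Z')_\gamma$ to $F$. The family $\gamma'$ is dense, so $g(\alpha'\cup\gamma')$ is a dense system on $F$. Hence, $T\sim F^+$. By symmetry, $T\sim(F')^+$.
\end{proof}

We fix a net $F$ and a surface $E=F^+$. A {\em tube about $E$} is a smooth embedding $\tau\colon E\times\mathbb R^m\to M$ which satisfies $\tau(y,0)=y$, induces the framing of $E$, and has $\diam\tau(y\times\mathbb R^m)\to 0$ as $y$ approaches $K$. We fix such a tube $\tau$. For every $r>0$ the set $\tau(E\times rD^m)$ is closed in $\mathbb S^n\setminus K$.

\begin{cor}
Every homeomorphism $h$ of $(\mathbb S^{n-1},K)$ extends to a homeomorphism $\psi$ of $\mathbb S^n$ such that $\psi(E)=E$ and
$$\psi\tau(y,u)=\tau(\psi(y),u)\quad\text{for all }y\in E,\ u\in D^m.$$
\end{cor}

\begin{proof}
We use the following consequence of smoothing theory. If $n\geq 5$, $f$ is a homeomorphism of $M\cong\mathbb R^n$ and $\varepsilon\colon M\to(0,\infty)$ is continuous, then there is a diffeomorphism $\varphi$ of $M$ with $|\varphi-f|<\varepsilon$. Indeed, any two smooth structures on the contractible manifold $M$ are concordant \cite[Essay IV]{ks}, and concordant structures are isotopic by an arbitrarily small isotopy \cite[Essay I, Theorem 4.1]{ks}.

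Apply this to the radial extension of $h$ with $\varepsilon(x)=1-|x|$. We obtain a diffeomorphism $\varphi$ of $M$ which extends by $h$ to a homeomorphism of $(B,K)$. Then $\varphi(F)$ is a net, and Proposition 2.7 gives $\varphi(E)\sim\varphi(F)^+\sim E$. Composing $\varphi$ with a small diffeomorphism, we may assume that it preserves $E$ with its framing. Then $\tau'(y,u)=\varphi\tau(\varphi^{-1}(y),u)$ is another tube about $E$.

We claim that $g\tau'=\tau$ on $E\times D^m$ for some small diffeomorphism $g$. The map $\tau(\tau')^{-1}$ is the identity on $E$ and on its normal bundle. Hence, the linear homotopy from the identity to this map is an isotopy near $E$. Its velocity vanishes on $E$. Cutting the velocity off in a sufficiently thin neighborhood of $E$ and integrating, we obtain a small diffeomorphism $g_0$ and a smooth function $\delta\colon E\to(0,1)$ with $g_0\tau'(y,u)=\tau(y,u)$ for $|u|\leq\delta(y)$. Fiberwise radial shrinking inside $\tau(E\times 2D^m)$ gives a small diffeomorphism $g_1$ with $g_1\tau(y,u)=\tau(y,\delta(y)u)$ for $u\in D^m$. Let $g_1'$ be the analogous diffeomorphism for $\tau'$. Then $g=g_1^{-1}g_0g_1'$ is as claimed.

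Finally, let $\psi=g\varphi$ on $M$, and let $\psi$ be the radial extension of $h$ on $\mathbb S^n\setminus M$.
\end{proof}

\section{Proof of Theorems 1.1 and 1.2}

We need three recognition theorems. Recall that an $ENR$ $X$ is a {\em homology $n$-manifold} if $H_*(X,X\setminus x;\mathbb Z)\cong H_*(\mathbb R^n,\mathbb R^n\setminus 0;\mathbb Z)$ for all $x\in X$. It has the {\em disjoint disks property} if any two maps $D^2\to X$ can be approximated by maps with disjoint images. For $n\geq 5$ the following holds.
\begin{itemize}
\item[(R1)] A connected $ENR$ homology $n$-manifold, some non-empty open subset of which is a manifold, is a cell-like image of an $n$-manifold (Quinn \cite{qu}).
\item[(R2)] An $ENR$ which is a cell-like image of an $n$-manifold and has the disjoint disks property is an $n$-manifold (Edwards \cite{ed}, see also \cite{d3}).
\item[(R3)] A closed topological $n$-manifold homotopy equivalent to $\mathbb S^n$ is homeomorphic to $\mathbb S^n$ (Newman \cite{ne}).
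\end{itemize}

\textit{Proof of Theorem $1.2$.}
Remove a smooth open ball from a homology $m$-sphere with fundamental group $P$. We obtain a compact acyclic $m$-manifold $H$ with $\partial H=\partial D^m$ and $\pi_1(H)=P$. Let $c\colon H\to D^m$ be the map which is the identity on the boundary and collapses the complement of an open collar to $0$. Each fiber of $c$ is a point or a copy of $H$.

Put $N=\tau(E\times\Int D^m)$ and
$$X_0=\big(\mathbb S^n\setminus(K\cup N)\big)\cup(E\times H),$$
where the two parts are glued along $E\times\partial H$ by $\tau$. This is an $n$-manifold without boundary. Let $X=X_0\cup K$. Define $q\colon X\to\mathbb S^n$ by $q(y,z)=\tau(y,c(z))$ on $E\times H$, and as the identity elsewhere. We give $X$ the topology generated by the open subsets of $X_0$ and the preimages under $q$ of open subsets of $\mathbb S^n$.

The map $q\colon X_0\to\mathbb S^n\setminus K$ is proper, so $X$ is compact. It is also Hausdorff and second countable, hence metrizable. By the countable sum theorem, $\dim X=n$. A sequence $x_i\in X$ converges to $p\in K$ if and only if $q(x_i)\to p$. We identify $\mathbb S^n\setminus N$ with the corresponding subset of $X$, and denote the copy of $\mathbb S^{n-1}$ in $X$ by $\Sigma$. The first three claims will show that $X$ is a sphere.

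\smallskip
\textit{Claim $1$. Let $Q$ be a dense subset of $K$. There are a map $s\colon\mathbb S^n\to X$ and a homotopy $G\colon X\times[0,1]\to X$ from the identity to $sq$ such that:
\begin{itemize}
\item[(i)] $s(p)=G(p,t)=p$ for all $p\in K$ and $t\in[0,1]$;
\item[(ii)] $s(\mathbb S^n\setminus K)$ and $G(X_0\times[0,1])$ are contained in $X_0\cup Q$.
\end{itemize}}

\smallskip
Let $CH=(H\times[0,1])/(H\times 1)$ be the cone with base $H=H\times 0$. We first extend the inclusion of $E\times H$ to a map $r\colon E\times CH\to X_0\cup Q$.

Triangulate $E$ so that the simplices form a $K$-null family. For each vertex $v$ choose $p_v\in Q$ with $|v-p_v|\leq 2\operatorname{dist}(v,K)$. By Lemma 2.6(b), there are paths $\lambda_v$ from $v$ to $p_v$, with $\lambda_v([0,1))\subset E$, whose diameters tend to $0$. Put
$$r(v,[z,t])=(\lambda_v(t),z)\ \text{ for }t<1,\qquad r(v,[z,1])=p_v.$$
This is continuous on $v\times CH$ because the sets $\lambda_v(t)\times H$ converge to $p_v$ as $t\to 1$.

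Let $\sigma$ be a simplex of dimension $k\geq 1$, and suppose $r$ is already defined on
$$R_\sigma=(\sigma\times H)\cup(\partial\sigma\times CH).$$
This polyhedron is homeomorphic to the join of $\partial\sigma$ and $H$, that is, to the $k$-fold suspension of $H$. Since $H$ is connected and acyclic, $R_\sigma$ is simply connected and acyclic. So it is an $AR$. We extend $r$ over $\sigma\times CH$ by composing it with a retraction $\sigma\times CH\to R_\sigma$. By induction, $r$ is defined on $E\times CH$ and
$$r(\sigma\times CH)\subset(\sigma\times H)\cup\bigcup_{v\in\sigma}r(v\times CH),$$
where $v$ runs over the vertices of $\sigma$. Consequently,
\begin{equation}\label{conv}
r(y\times CH)\to p\quad\text{whenever } y\to p\in K.
\end{equation}

Identify $D^m$ with the cone over $\partial H$ in $CH$. Because $CH$ is an $AR$, there is a homotopy $\kappa_t\colon H\to CH$, fixed on $\partial H$, from the inclusion to $c$. Define
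$$s(\tau(y,u))=r(y,u),\qquad G((y,z),t)=r(y,\kappa_t(z))$$
for $y\in E$, $u\in D^m$ and $z\in H$. On $\mathbb S^n\setminus N$ let $s$ and all $G(\cdot,t)$ be the identity. These definitions agree on $E\times\partial H$. Continuity at the points of $K$ follows from (\ref{conv}), and (i), (ii) hold by construction.

\smallskip
\textit{Claim $2$. $X$ is an $ENR$ homology $n$-manifold homotopy equivalent to $\mathbb S^n$.}

\smallskip
Take $s$ and $G$ from Claim 1, and let $O$ be a neighborhood in $X$ of a point $p\in K$. By (i), there is an open ball $V\subset\mathbb R^n$ about $p$ such that $s(V)$ and $G(q^{-1}(V)\times[0,1])$ lie in $O$. The inclusion of $q^{-1}(V)$ is then homotopic in $O$ to the map $sq$, which factors through the contractible set $V$. So $X$ is locally contractible. Being a finite-dimensional compactum, it is an $ENR$.

The map $q$ is a closed surjection with acyclic fibers, and $q^{-1}(p)=\{p\}$ for $p\in K$. By the Vietoris-Begle theorem, both $q$ and its restriction $X\setminus p\to\mathbb S^n\setminus p$ induce isomorphisms of \v{C}ech cohomology with coefficients in any field. All these spaces are $ENR$s, so the same holds for singular cohomology, and therefore for integral homology. Thus, $X$ has the homology of $\mathbb S^n$, and its local homology at each $p\in K$ is that of $\mathbb R^n$. The other points of $X$ are manifold points. Finally, the identity of $X$ factors up to homotopy through $\mathbb S^n$, so $X$ is simply connected. By Whitehead's theorem, $q$ is a homotopy equivalence.

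\smallskip
\textit{Claim $3$. $X$ has the disjoint disks property.}

\smallskip
Since $K$ has no isolated points, it contains disjoint countable dense sets $Q_1$ and $Q_2$. Let $s_i$ and $G_i$ be provided by Claim 1 for $Q_i$. Consider maps $f_1,f_2\colon D^2\to X$ and $\varepsilon>0$.

By (i), the tracks of $G_1$ and $G_2$ have diameters $<\varepsilon$ on some neighborhood of $K$. Choose a map $\theta\colon X\to[0,1]$ vanishing outside this neighborhood and equal to $1$ on a smaller open neighborhood $O$ of $K$. The map
$$f_i'(x)=G_i\big(f_i(x),\theta(f_i(x))\big)$$
is $\varepsilon$-close to $f_i$, and it equals $s_iqf_i$ on the open set $W_i=f_i^{-1}(O)$.

By general position and the Baire theorem, $qf_1$ and $qf_2$ can be approximated arbitrarily well by maps $g_1,g_2\colon D^2\to\mathbb S^n$ whose images are disjoint from each other and from $Q_1\cup Q_2$. Fix in advance functions $\chi_i\colon D^2\to[0,1]$ which have compact support in $W_i$ and equal $1$ near $f_i^{-1}(K)$. Let $g_i'(x)$ be the point with parameter $\chi_i(x)$ on the short geodesic from $qf_i(x)$ to $g_i(x)$. On the set $\{\chi_i<1\}$ the map $qf_i$ stays a positive distance away from $K$. So, for sufficiently close approximations, $g_i'$ misses $K$ on this set.

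Define $f_i''=s_ig_i'$ on $W_i$ and $f_i''=f_i'$ outside the support of $\chi_i$. This is a continuous map, and it is $\varepsilon$-close to $f_i'$ if $g_i$ is close enough to $qf_i$. By (i) and (ii),
$$f_i''(D^2)\cap K\subset\big(g_i(D^2)\cap K\big)\cup Q_i,\qquad i=1,2.$$
The two sets on the right are disjoint. Hence, $f_1''(D^2)\cap f_2''(D^2)$ is a compact subset of the manifold $X_0$. Since $n\geq 5$, a further arbitrarily small general position move near this compact set makes the images disjoint. This proves Claim 3.

\smallskip
By Claims 2 and 3 and theorems (R1)--(R3), $X$ is homeomorphic to $\mathbb S^n$. Let $e$ be the inclusion $\mathbb S^{n-1}=\Sigma\subset X$ followed by such a homeomorphism. It remains to check conditions (1)--(4) for the pair $(X,\Sigma)$.

\smallskip
\textit{Claim $4$. Conditions $(2)$, $(3)$ and $(4)$ hold.}

\smallskip
The complement of $\Sigma$ in $X$ is the disjoint union of the open sets $\mathbb S^n\setminus B$ and $U=(M\setminus N)\cup(E\times H)$. The closure of the first one is an $n$-cell. The set $M\setminus N$ is a deformation retract of $M\setminus E$. It is connected and simply connected because $E$ has codimension $m\geq 3$. The sphere $\partial H$ is simply connected too. So, by van Kampen's theorem,
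$$\pi_1(U)\cong\big(\pi_1(E)\times P\big)/\pi_1(E)\cong P,$$
which proves (3).

Define $\rho\colon X_0\to H/\partial H$ by projecting $E\times H$ to $H$ and sending the rest of $X_0$ to the base point. The restriction of $\rho$ to any manifold $Y=y\times H$, $y\in E$, induces an isomorphism of fundamental groups. Hence, $\pi_1(Y)\to\pi_1(X\setminus K)$ is injective. By (N1), every neighborhood of a point of $K$ contains such a manifold $Y$. This is (4).

Near a point of $\Sigma\setminus K$ the pair $(X,\Sigma)$ coincides with $(\mathbb S^n,\mathbb S^{n-1})$, so $\Sigma$ is locally flat there. If $\Sigma$ were locally flat at some $p\in K$, every $Y$ sufficiently close to $p$ would be contractible in $X\setminus\Sigma$, contrary to (4). This proves (2).

\smallskip
\textit{Claim $5$. Condition $(1)$ holds.}

\smallskip
By (2), every homeomorphism of $(X,\Sigma)$ preserves $K$. Conversely, let $h$ be a homeomorphism of $(\mathbb S^{n-1},K)$, and take $\psi$ from Corollary 2.8. Define $\Psi\colon X\to X$ by $\Psi=\psi$ on $\mathbb S^n\setminus N$ and $\Psi(y,z)=(\psi(y),z)$ on $E\times H$. By Corollary 2.8, the two formulas agree on $E\times\partial H$. So $\Psi$ is a bijection which is continuous on $X_0$. Since $q\Psi=\psi q$, it is also continuous at the points of $K$. Therefore, $\Psi$ is a homeomorphism of $X$ extending $h$. $\Box$

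\smallskip
\textit{Proof of Theorem $1.1$.} Apply Theorem 1.2 with $K=\mathbb S^{n-1}$. $\Box$

\section{Proof of Corollaries 1.3 and 1.4}

\textit{Proof of Corollary $1.3$.}
Apply Theorem 1.2 to the standard sphere $K=\mathbb S^k\subset\mathbb S^{n-1}$. Every homeomorphism of $K$ extends over $\mathbb S^{n-1}$ by iterated suspension. So, by Theorem 1.2(1), $e(K)$ is strongly homogeneously embedded. Suppose $e(K)$ is locally flat at a point $p$. Then $p$ has a neighborhood $O$ with $O\setminus e(K)$ homeomorphic to $\mathbb R^n\setminus\mathbb R^k$. Each component of this set has trivial or infinite cyclic fundamental group. By Theorem 1.2(4), one of these groups contains the non-abelian group $P$, a contradiction. $\Box$

\smallskip
\textit{Proof of Corollary $1.4$.}
Take $K=\mathbb S^{n-1}$ in Theorem 1.2 and put $C=U\cup\Sigma$. The closure of $\mathbb S^n\setminus C$ is an $n$-cell with boundary $\Sigma$. Removing an interior point of this cell, we see that $C$ is a retract of $\mathbb R^n$. So $C$ is an $AR$. By invariance of domain, every homeomorphism of $C$ preserves $U$ and $\Sigma$. The compactly supported homeomorphisms of the connected manifold $U$ act transitively on it. A homeomorphism of $(\mathbb S^n,\Sigma)$ cannot interchange the two complementary domains, because their fundamental groups differ. Hence, by Theorem 1.2(1), $\Sigma$ is also an orbit.

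If $C$ were a manifold with boundary, its boundary would be $\Sigma$. Each point of $\Sigma$ would then have a neighborhood meeting $U$ in a contractible set, contrary to Theorem 1.2(4). $\Box$

\begin{thebibliography}{99}

\bibitem{bb} R.~H.~Bing and K.~Borsuk, \textit{Some remarks concerning topologically homogeneous spaces}, Ann. of Math. \textbf{81} (1965), 100--111.

\bibitem{bo} H.~G.~Bothe, \textit{Ein homogen wilder Knoten}, Fund. Math. \textbf{60} (1967), 271--283.

\bibitem{bc} C.~E.~Burgess and J.~W.~Cannon, \textit{Embeddings of surfaces in $E^3$}, Rocky Mountain J. Math. \textbf{1} (1971), 259--344.

\bibitem{ca} J.~W.~Cannon, \textit{Shrinking cell-like decompositions of manifolds. Codimension three}, Ann. of Math. \textbf{110} (1979), 83--112.

\bibitem{d1} R.~J.~Daverman, \textit{Embeddings of $(n-1)$-spheres in Euclidean $n$-space}, Bull. Amer. Math. Soc. \textbf{84} (1978), 377--405.

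\bibitem{d2} R.~J.~Daverman, \textit{Embedding phenomena based upon decomposition theory: wild Cantor sets satisfying strong homogeneity properties}, Proc. Amer. Math. Soc. \textbf{75} (1979), 177--182.

\bibitem{d3} R.~J.~Daverman, \textit{Decompositions of manifolds}, Academic Press, Orlando, 1986.

\bibitem{dv} R.~J.~Daverman and G.~A.~Venema, \textit{Embeddings in manifolds}, Graduate Studies in Mathematics \textbf{106}, Amer. Math. Soc., Providence, 2009.

\bibitem{dw} R.~J.~Daverman and J.~J.~Walsh, \textit{Acyclic decompositions of manifolds}, Pacific J. Math. \textbf{109} (1983), 291--303.

\bibitem{ed} R.~D.~Edwards, \textit{The topology of manifolds and cell-like maps}, Proc. Internat. Congress Math. (Helsinki, 1978), Acad. Sci. Fennica, Helsinki, 1980, 111--127.

\bibitem{ef} E.~G.~Effros, \textit{Transformation groups and $C^*$-algebras}, Ann. of Math. \textbf{81} (1965), 38--55.

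\bibitem{hi} M.~W.~Hirsch, \textit{Differential topology}, Graduate Texts in Mathematics \textbf{33}, Springer, New York, 1976.

\bibitem{ja} W.~Jakobsche, \textit{Homogeneous cohomology manifolds which are inverse limits}, Fund. Math. \textbf{137} (1991), 81--95.

\bibitem{ks} R.~C.~Kirby and L.~C.~Siebenmann, \textit{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies \textbf{88}, Princeton Univ. Press, Princeton, 1977.

\bibitem{ne} M.~H.~A.~Newman, \textit{The engulfing theorem for topological manifolds}, Ann. of Math. \textbf{84} (1966), 555--571.

\bibitem{qu} F.~Quinn, \textit{An obstruction to the resolution of homology manifolds}, Michigan Math. J. \textbf{34} (1987), 285--291.

\bibitem{rss} D.~Repov\v{s}, A.~B.~Skopenkov and E.~V.~\v{S}\v{c}epin, \textit{$C^1$-homogeneous compacta in $\mathbb R^n$ are $C^1$-submanifolds of $\mathbb R^n$}, Proc. Amer. Math. Soc. \textbf{124} (1996), 1219--1226.

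\bibitem{sh} A.~C.~Shilepsky, \textit{Homogeneity by isotopy for simple closed curves}, Duke Math. J. \textbf{40} (1973), 463--472.

\bibitem{v1} V.~Valov, \textit{Local cohomological properties of homogeneous ANR compacta}, arXiv:1411.3422.

\bibitem{v2} V.~Valov, \textit{Homogeneous locally compact spaces}, arXiv:2401.00341.

\end{thebibliography}
\end{document}
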